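\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Hb}{{\mathbb H}}
\newcommand{\Eb}{{\mathbb E}}
\newcommand{\Pb}{{\mathbb P}}
\newcommand{\Qb}{{\mathbb Q}}
\newcommand{\Tr}{\mathscr{T}}
\newcommand{\Fr}{\mathscr{F}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\lm}{\lambda}
\newcommand{\ph}{\varphi}
\newcommand{\rmi}{{\rm i}}
\newcommand{\sac}{\sigma_{\rm ac}}
\newcommand{\SL}{{\rm SL}_2(\R)}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
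\title[Extended states for the Laplacian on Galton--Watson trees]{Extended states for the Laplacian on supercritical Galton--Watson trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Laplacian on Galton--Watson trees, the local limits of sparse random graphs. For every supercritical offspring distribution of finite mean, the absolutely continuous spectrum contains an interval that starts at the bottom of the spectrum. This persists under independent edge weights of any bounded contrast. In particular, the quantum percolation threshold of the Laplacian on a regular tree is the classical one, unlike that of the adjacency operator. For mean offspring $1+\eps$, the absolutely continuous spectrum ends at an energy of exact order $\eps^3$.
\end{abstract}

\maketitle

\section{Introduction}

How much of the spectrum of a graph Laplacian is dictated by the vertex degrees? For sparse graphs, such as trees and planar graphs, Bonnefont, Gol\'enia and Keller \cite{BGK} showed that the Laplacian and the degree agree to leading order as quadratic forms. Hence the spectrum is discrete exactly when the degree tends to infinity, and the eigenvalues then follow the degrees. In a typical sparse graph, such as an Erd\H{o}s--R\'enyi graph of fixed mean degree, the degree fluctuates at random instead. Such a graph is locally a Galton--Watson tree, and its Laplacian resembles an Anderson model with the degree as potential. The basic question is whether this potential traps all states or leaves some absolutely continuous spectrum.

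The positive answers known to us are perturbative and go back to Klein's theorem \cite{Kl} for regular trees. Keller \cite{K} treated the Laplacian on Galton--Watson trees close to a deterministic tree, and Bordenave \cite{B} the adjacency operator for percolation with parameter close to one. Arras and Bordenave \cite{AB} allow offspring distributions of small relative variance and a small potential. This covers the adjacency operator of Poisson trees of large mean, but not their Laplacian, whose potential fluctuates on the scale of the band width. In the opposite direction, Becker and Oltman \cite{BO} proved that the adjacency operator of slightly supercritical percolation on a regular tree has no absolutely continuous spectrum.

We show that the Laplacian has absolutely continuous spectrum as soon as the tree is infinite. It is found at the very bottom of the spectrum, where the states come from rare regions and the density of states has a Lifshitz tail, see \cite{HMT}.

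Closest in spirit is the work of Aizenman and Warzel \cite{AW} on resonant delocalization. For random potentials with a regular density on a regular tree, they obtain extended states when the sums of the Green function over spheres grow exponentially, in the sense of moments. This makes rigorous an instability first studied in \cite{AAT}. We prove a criterion of this kind which needs no density, using Li's theorem \cite{Li} on the Fourier decay of Furstenberg measures. For the Laplacian, conservation of electric current puts the energy zero exactly on the threshold of the criterion, whatever the disorder. A small positive energy then tips the balance.

We now describe the model. Let $(p_j)_{j\ge0}$ be an offspring distribution with mean $c\in(1,\infty)$, and let $\Tr$ be the Galton--Watson tree with root $o$. The edge from a vertex $x$ to its parent $x^-$ carries a weight $b_x$. The weights are independent of each other and of the tree, and have a common distribution whose support lies in $(0,1]$ and has minimum $b_->0$. The main case is $b\equiv1$. The Laplacian
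\[
\Delta\ph(x):=\sum_{y\sim x}b_{xy}(\ph(x)-\ph(y)),\qquad b_{xx^-}=b_{x^-x}:=b_x,
\]
is essentially selfadjoint on the finitely supported functions in $\ell^2(\Tr)$ by \cite[Theorem~6]{KL}. Put
\[
k:=\min\{j\ge1\mid p_j>0\},\qquad
\lm_*:=\begin{cases}0&\text{if }p_0>0,\\ b_-(\sqrt k-1)^2&\text{if }p_0=0.\end{cases}
\]
We write $\Pb_*$ and $\Eb_*$ for probability and expectation given that $\Tr$ is infinite.

\begin{thm}\label{t:main}
There is a deterministic $\lm_1>\lm_*$ such that $\Pb_*$-almost surely:
\begin{itemize}
\item[(a)] $\inf\sigma(\Delta)=\lm_*$ and $[\lm_*,\lm_1]\subseteq\sac(\Delta)$.
\item[(b)] The absolutely continuous part of the spectral measure of $\delta_o$ has positive density almost everywhere on $[\lm_*,\lm_1]$.
\end{itemize}
\end{thm}

\begin{cor}\label{c:perc}
For bond percolation on the $(d+1)$-regular tree, $d\ge2$, the Laplacian of the open subgraph almost surely has absolutely continuous spectrum if $p>1/d$, and has none if $p\le1/d$.
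\end{cor}

Near criticality we determine the size of the region of extended states.

\begin{thm}\label{t:critical}
Let $B\ge1$. Assume $b\equiv1$, $p_1,p_2\ge1/B$, $\sum_j j^2p_j\le B$ and $c=1+\eps$. There are $\eps_0,C>0$, depending only on $B$, such that for $\eps\le\eps_0$, $\Pb_*$-almost surely:
\begin{itemize}
\item[(a)] $\sac(\Delta)\subseteq[0,C\eps^3]$.
\item[(b)] For every $\delta>0$ there is $a=a(B,\delta)>0$ such that, for all $t\le a\eps^3$, the density in Theorem~\ref{t:main}~(b) is positive on a subset of $[0,t]$ of measure at least $(1-\delta)t$.
\end{itemize}
In particular, $\sup\sac(\Delta)$ lies between two constant multiples of $\eps^3$.
\end{thm}

\begin{rem}
(a) The scale $\eps^3$ is the mean field value of the crossover from phonons to fractons in the picture of Alexander and Orbach \cite{AO}.\\
(b) We do not claim that the spectrum in $[\lm_*,\lm_1]$ is purely absolutely continuous, since finite subtrees can produce embedded eigenvalues. Nor do we determine the type of the singular spectrum above $C\eps^3$.
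\end{rem}

Section~\ref{s:transfer} introduces the transfer matrices, and Section~\ref{s:criterion} contains the criterion for extended states. Theorem~\ref{t:main} is proved in Section~\ref{s:bottom} and Theorem~\ref{t:critical} in Section~\ref{s:critical}. Examples, including Corollary~\ref{c:perc}, are in Section~\ref{s:examples}. Two tools from analysis are stated in the appendix.

\section{Admittances and transfer matrices}\label{s:transfer}

Let $f$ be the generating function of $(p_j)$, let $q$ be the extinction probability, and put $\eps_*:=1-f'(q)>0$. A vertex $x$ has generation $|x|$ and $N_x$ children. We give the root an auxiliary parent $o^-\notin\Tr$ and an independent weight $b_o$. Let $\Tr_x$ be the weighted tree of descendants of $x$, together with $b_x$, and let $\Delta_x$ be its Laplacian, without the edge to $x^-$. For $s\in\C\setminus(-\infty,0]$ define
\[
K_x(s):=\frac1{\langle\delta_x,(\Delta_x+s)^{-1}\delta_x\rangle},\qquad
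\ka_x:=\frac{b_xK_x}{b_x+K_x},\qquad F_x:=\log\Big(1+\frac{K_x}{b_x}\Big).
\]
We often drop the index $o$. The Schur complement formula gives
\begin{equation}\label{e:rec}
K_x=s+\sum_{y^-=x}\ka_y .
\end{equation}
Let $\Hb$ be the upper half plane. The three functions belong to the class $\Bc$ of holomorphic functions on $\C\setminus(-\infty,0]$ which are non-negative on $(0,\infty)$ and have non-negative imaginary part on $\Hb$. For $h\in\Bc$ we write $h(-E):=\lim_{\eta\downarrow0}h(-E+\rmi\eta)$.

\begin{defi}
An energy $E>0$ is \emph{regular} if almost surely $K(-E)$ and $\ka(-E)$ exist and are finite and non-zero. We let $\Sigma$ be the set of regular $E$ with $\Pb(\Im K(-E)>0)>0$.
\end{defi}

By Fubini's theorem almost every $E>0$ is regular.

\begin{lemma}\label{l:Sigma}
$\Pb_*$-almost surely, the absolutely continuous part of the spectral measure of $\delta_o$ is equivalent to Lebesgue measure on $\Sigma$, and $\sac(\Delta)$ is the essential closure of $\Sigma$.
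\end{lemma}
\begin{proof}
For regular $E$, the value $K_o(-E)$ is real if and only if $K_y(-E)$ is real for all children $y$. So the probability that it is real is a fixed point of $f$, that is, $q$ or $1$. It is real on finite trees. Hence, for $E\in\Sigma$, it is $\Pb_*$-almost surely not real. The density in question is $\pi^{-1}|\Im (1/K_o(-E))|$, so Fubini's theorem gives the first claim. Every diagonal entry of the resolvent is a finite continued fraction in $s$ and finitely many $\ka_y$, with real coefficients. Its boundary values are therefore real almost everywhere off $\Sigma$.
\end{proof}

Matrices act on the Riemann sphere as M\"obius maps. Put
\[
U(S):=\begin{pmatrix}1&S\\0&1\end{pmatrix},\qquad
A(b,S):=\begin{pmatrix}1&0\\1/b&1\end{pmatrix}U(S).
\]
For a vertex $x$ with ancestors $o=x_0,\dots,x_n=x$, let $S_j:=K_{x_j}-\ka_{x_{j+1}}$ and
\[
M_x:=A(b_{x_0},S_0)\cdots A(b_{x_{n-1}},S_{n-1}),\qquad
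\psi_x:=\exp\Big(-\sum_{j<n}F_{x_j}\Big).
\]
The matrix $U(-\ka_{x_j})A(b_{x_j},S_j)U(\ka_{x_{j+1}})$ is lower triangular, with diagonal $(e^{-F_{x_j}},e^{F_{x_j}})$ and lower left entry $1/b_{x_j}$. Therefore
\begin{equation}\label{e:triang}
M_x=U(\ka_o)\begin{pmatrix}\psi_x&0\\(M_x)_{21}&1/\psi_x\end{pmatrix}U(-\ka_x),\qquad
(M_x)_{21}=\sum_{j<n}\frac{\psi_x}{b_{x_j}\psi_{x_j}\psi_{x_{j+1}}},
\end{equation}
and in particular
\begin{equation}\label{e:psi}
\ka_o=M_x\ka_x,\qquad 1/\psi_x=(M_x)_{21}\ka_x+(M_x)_{22}.
\end{equation}
For $n\ge1$ the ratio $(M_x)_{22}/(M_x)_{21}$ is the term $r_n$ of the recursion
\begin{equation}\label{e:back}
r_1=S_0+b_{x_0},\qquad r_{j+1}=S_j+(1/b_{x_j}+1/r_j)^{-1}.
\end{equation}

Let $\widehat N$ take the value $j-1$ with probability $jp_j/c$, and let $S:=s+\sum_{i=1}^{\widehat N}\ka_i$ with independent copies $\ka_i$ of $\ka$. Let $M_n=M_n(s)$ be a product of $n$ independent copies of $A(b,S)$, where $b$ and $S$ are independent. As $M_x$ does not involve $\Tr_x$, the branching property gives, for $\Phi\ge0$,
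\begin{equation}\label{e:many}
\Eb\sum_{|x|=n}\Phi(M_x,\Tr_x)=c^n\,\Eb\,\Phi(M_n,\Tr),\qquad\text{with $M_n$ and $\Tr$ independent}.
\end{equation}

For real $s>-\inf\sigma(\Delta)$ we also use the standard electrical interpretation. The number $\ka(s)$ is the infimum of
\[
\sum_{x\in\Tr}\big(b_x(\ph(x^-)-\ph(x))^2+s\ph(x)^2\big)
\]
over finitely supported $\ph$ with $\ph(o^-)=1$. In the form domain the infimum is attained at $u=b_o(\Delta+b_o\mathbf 1_{\{o\}}+s)^{-1}\delta_o$, and
\begin{equation}\label{e:u}
u(x)=\psi_xe^{-F_x},\qquad \ka'(s)=\sum_{x\in\Tr}u(x)^2 .
\end{equation}
The current entering $x$ is $\theta_x:=\psi_x\ka_x$.

\section{A criterion for extended states}\label{s:criterion}

The next theorem reduces the existence of extended states to one inequality for a finite product of transfer matrices.

\begin{thm}\label{t:criterion}
There is $\lm^*>\lm_*$, with $\lm^*=4b_-$ if $p_1>0$, such that for almost every $E\in(\lm_*,\lm^*)\setminus\Sigma$
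\begin{equation}\label{e:criterion}
c^n\,\Eb\,\|M_n(-E)\|^{-1}\le1
\end{equation}
for all $n\ge1$ and every submultiplicative matrix norm.
\end{thm}

The proof needs two lemmas. The first shows that branching turns discrete randomness into a density.

\begin{lemma}\label{l:smooth}
Let $s\in\R$, and let $\nu$ be a probability measure on $\R$ which solves \eqref{e:rec} as an equation for the law of $\ka$. If the corresponding $S$ is not almost surely constant, then $\nu$ dominates a positive multiple of Lebesgue measure on some interval.
\end{lemma}
\begin{proof}
We first find a Furstenberg measure below $\nu$. Let $\beta<1$ be the maximum of $1/c$ and the mass of the largest atom of $S$. Choose $\alpha\in(0,1)$ and $R$ with $\Eb(1-\alpha)^{\widehat N}-\Pb(|S|>R)>\beta$. The set
\[
\mathcal C:=\Big\{h\in L^\infty(\nu)\ \Big|\ 0\le h\le1,\ \int h\,d\nu=\alpha\Big\}
\]
is convex and weak-$*$ compact. For $h\in\mathcal C$ define a measure on $\SL$ by
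\[
\sigma_h(\,\cdot\,):=\Eb\Big[\mathbf 1\{A(b,S)\in\cdot\,,\ |S|\le R\}\prod_{i\le\widehat N}(1-h(\ka_i))\Big].
\]
Its mass $m_h$ exceeds $\beta$. Mark each child $y$ of the root independently with probability $h(\ka_y)$. Then $c\,\sigma_h*(h\nu)$ is the law of $\ka_o$ restricted to the event that exactly one child $y$ is marked and $|K_o-\ka_y|\le R$. This measure is at most $\nu$. Since $cm_h\ge1$, we get $m_h^{-1}\sigma_h*(h\nu)=\tilde h\nu$ with $\tilde h\in\mathcal C$. The map $h\mapsto\tilde h$ is continuous, because weak-$*$ convergence of bounded functions passes to their tensor products. By the Schauder--Tychonoff theorem it has a fixed point $h$. So $h\nu/\alpha$ is stationary for the compactly supported probability measure $\sigma_h/m_h$.

As $m_h$ exceeds every atom of $S$, Fubini's theorem shows that the support of $\sigma_h$ contains matrices $A(b,S)$ and $A(b,S')$ with the same $b$ and $S\ne S'$. The Zariski closure of the semigroup they generate is a group containing $U(S-S')$. It thus contains all upper, and then all lower, unipotent matrices, and equals $\SL$. Theorem~\ref{t:Li} now provides a compactly supported measure $0\ne\rho_0\le\nu$ with $|\hat\rho_0(\xi)|\le C(1+|\xi|)^{-\gamma}$ for some $\gamma>0$.

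Fix $j\ge2$ with $p_j>0$. Suppose that $0\neq\rho\le\nu$ has compact support and lies in the Sobolev space $H^r$. Then $\tau:=\rho*\rho_0^{*(j-1)}$ lies in $H^{r+\gamma}$ and is not a point mass. Choose $y_0\neq-s-b_-$ in its support. For $b$ near $b_-$, the maps $g_b(y):=b(s+y)/(b+s+y)$ form a smooth family of diffeomorphisms near $y_0$. For a smooth cutoff $0\le\chi\le1$ at $y_0$ and small $\delta$, the measure
\[
p_j\,\Eb\big[\mathbf 1\{b\le b_-+\delta\}\,(g_b)_*(\chi\tau)\big]
\]
is therefore non-zero, compactly supported and in $H^{r+\gamma}$. By \eqref{e:rec} it is at most $\nu$. Starting from $\rho_0\in H^{-1}$ we reach $H^1$, and hence a continuous density, in finitely many steps.
\end{proof}

The second lemma uses a periodic tree whose spectrum starts at $\lm_*$.

\begin{lemma}\label{l:window}
There is $\lm^*$ as in Theorem~\ref{t:criterion} such that for almost every $E\in(\lm_*,\lm^*)\setminus\Sigma$:
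\begin{itemize}
\item[(a)] There is $w_0\in\Hb$ such that, for every neighborhood $W$ of $w_0$ and all small $\eta>0$, we have $\Pb(\ka(-E+\rmi\eta)\in W)>0$.
\item[(b)] The law $\nu$ of $\ka(-E)$ has support $\R$.
\item[(c)] The law of $M_6(-E)$ dominates a measure with a continuous and strictly positive density on $\SL$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $g(y):=b_-y/(b_-+y)$. Put $\phi_s(w):=g(s+kw)$ if $p_0=0$, and $\phi_s(w):=g(s+(k-1)g(s)+w)$ if $p_0>0$. In the second case $k-1$ children are leaves. By \eqref{e:rec}, $\phi_s$ maps the support of the law of $\ka(s)$ in the Riemann sphere into itself. Normalized to determinant one, $\phi_{-E}$ has trace
\[
\frac{k+1-E/b_-}{\sqrt k},\qquad\text{respectively}\qquad 2-\frac E{b_-}-\frac{(k-1)E}{b_--E}.
\]
The trace decreases strictly from $2$ to $-2$ on an interval $(\lm_*,\lm^*)$. On this interval $\phi_{-E}$ is a rotation about a point $w_0\in\Hb$, and it has infinite order for all but countably many $E$. This proves (b). For $s=-E+\rmi\eta$ with $\eta$ small, $\phi_s$ has a fixed point near $w_0$ and maps $\Hb$ onto a proper subset of $\Hb$. By the Schwarz lemma its iterates converge to the fixed point, which proves (a).

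Call a measure \emph{full} if it charges every set of positive Lebesgue or Haar measure. By (b) and Lemma~\ref{l:smooth}, $\nu^{*j}$ is full for $j\ge2$. By \eqref{e:rec}, so are $\nu$ and the law of $S$. For fixed $b_1,b_2$, the lower left entry of $U(S_0)A(b_1,S_1)A(b_2,S_2)$ is $(b_1+b_2+S_1)/(b_1b_2)$. Where it is non-zero, $S_0$ and $S_2$ are affine coordinates for the two diagonal entries. Hence the law of $M_3$ is full, and dominates a bounded integrable density $\ph$ which is positive almost everywhere. The convolution $\ph*\ph$ is continuous and strictly positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:criterion}]
Let $E\notin\Sigma$ be regular and as in Lemma~\ref{l:window}. Write $M_n=M_n(-E)$, and suppose \eqref{e:criterion} fails for some $n=m$ and some norm. By independence, submultiplicativity and the equivalence of norms, there is $\vartheta>1$ with $c^n\Eb\|M_n\|^{-1}\ge\vartheta^n$ for all large multiples $n$ of $m$. Here and below the norm is Euclidean.

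\emph{The product often returns to a bounded set.} Let $\pi_i:=\Pb(e^i\le\|M_n\|<e^{i+1})$ for $i\ge0$. The terms with $i>n\log c$ contribute at most $c^{-n}$ to $\sum_ie^{-i}\pi_i$. So for some $i$
\[
c^ne^{-i}\pi_i\ge\frac{\vartheta^n-1}{1+n\log c}.
\]
Let $g={\rm diag}(t,1/t)$ and $g'={\rm diag}(t',1/t')$ with $t,t'\in[e^i,e^{i+1})$. The matrices $G\in\SL$ with $|G_{11}|\le e^{-2i}$, $1\le G_{21}\le2$ and $|G_{22}|\le1$ satisfy $\|G\|\le4$ and $\|gGg'\|\le20$. Their Haar measure is a constant times $e^{-2i}$. By the singular value decomposition and the bi-invariance of Haar measure, such a set of $G$ exists for all $g,g'$ with norms in $[e^i,e^{i+1})$. Lemma~\ref{l:window}~(c) gives $\Pb(\|M_{2n+6}\|\le20)\ge\delta(e^{-i}\pi_i)^2$ with $\delta>0$ independent of $n$. Thus $c^{2n}\Pb(\|M_{2n+6}\|\le20)$ is unbounded.

Let $W_r$ be the closed hyperbolic ball of radius $r$ about $w_0$. Uniformly on compact subsets of $\Hb$, a further factor $M_6$ sends a given point into $W_1$ with probability bounded below. We can therefore fix $n$ with
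\begin{equation}\label{e:return}
c^n\inf_{w\in W_2}\Pb(M_nw\in W_1)>2 .
\end{equation}

\emph{Real boundary values are unstable.} Let $s=-E+\rmi\eta$ and $p(\eta):=\Pb(\ka(s)\in W_2)$. For $|x|=n$, let $\Omega_x$ be the event that
\begin{itemize}
\item $\ka_y(s)\notin W_2$ for all $y\ne x$ with $|y|=n$, and
\item $M_x(s)w$ is within hyperbolic distance $1$ of $M_x(-E)w$ for all $w\in W_2$.
\end{itemize}
This event does not involve $\Tr_x$. All boundary values are real, so dominated convergence gives $\Eb\sum_{|x|=n}\mathbf 1_{\Omega_x^c}\to0$ as $\eta\to0$. The events
\[
\Omega_x\cap\{\ka_x(s)\in W_2,\ M_x(-E)\ka_x(s)\in W_1\},\qquad |x|=n,
\]
are disjoint, and each implies $\ka_o(s)\in W_2$. Conditioning on $\ka_x(s)$ and using \eqref{e:many} and \eqref{e:return}, we obtain $p(\eta)\ge(2-o(1))p(\eta)$. Hence $p(\eta)=0$ for small $\eta$, contrary to Lemma~\ref{l:window}~(a).
\end{proof}

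\section{The bottom of the spectrum}\label{s:bottom}

We now show that \eqref{e:criterion} fails just above $\lm_*$. From here on, functions of $s$ written without an argument, and their derivatives, are understood as limits for $s\downarrow-\lm_*$. We put $|w|_1:=\min(|w|,1)$. The model is \emph{deterministic} if $N_o$ and $b_o$ are almost surely constant.

Although the spectrum reaches down to $\lm_*$, the admittance has a first order expansion there which is valid up to the real axis.

\begin{thm}\label{t:expansion}
If the model is not deterministic, then $\Eb\ka'<\infty$ and
\[
\Eb\,|\ka(-\lm_*+z)-\ka-z\ka'|_1=o(|z|)\qquad\text{as }z\to0\text{ in }\Hb .
\]
\end{thm}

\subsection{Currents}
If $\lm_*=0$, then $\ka$ is the effective conductance from $o^-$ to infinity, which vanishes on finite trees. Under $\Pb_*$, the vertices with infinitely many descendants form a Galton--Watson tree whose unbranched segments have mean length $1/\eps_*$, see \cite[Chapter~5]{LP}. Split a unit flow equally between two branches at each branching. Thomson's principle gives
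\begin{equation}\label{e:thomson}
\Eb_*[1/\ka]\le 2/(b_-\eps_*).
\end{equation}

If $\lm_*>0$, put $\beta:=b_-(1-k^{-1/2})$. Applying $(v-w)^2\ge(1-k^{-1/2})v^2-(k^{1/2}-1)w^2$ to each edge yields, for finitely supported $\ph$,
\begin{multline}\label{e:hardy}
\sum_x\big(b_x(\ph(x^-)-\ph(x))^2-\lm_*\ph(x)^2\big)\\
\ge\beta\ph(o^-)^2+\sum_x\big((b_x-b_-)(\ph(x^-)-\ph(x))^2+\beta(N_x-k)\ph(x)^2\big).
\end{multline}
Hence $\Delta\ge\lm_*$, $\ka\ge\beta$ and $S\ge(k-1)\beta-\lm_*=\lm_*/\sqrt k$.

In both cases $0\le\ka\le1$ and $K,S\ge0$. So $M_n$ has non-negative entries, $(M_n)_{22}\ge1$, and $(M_n)_{21}\le(n/b_-)(M_n)_{22}$ by \eqref{e:back}. Equation \eqref{e:rec} becomes Kirchhoff's law
\begin{equation}\label{e:kirchhoff}
\sum_{y^-=x}\theta_y=\theta_x+\lm_*u(x).
\end{equation}
For $a>0$ let $V_a(M):=aM_{21}+M_{22}$. If $\ka_x>0$, then \eqref{e:psi} gives
\begin{equation}\label{e:sandwich}
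\frac{\min(\ka_x,a)}{V_a(M_x)}\le\theta_x\le\frac{\max(\ka_x,a)}{V_a(M_x)}.
\end{equation}

\begin{lemma}\label{l:decay}
Assume the model is not deterministic. Then $\tau_n:=c^n\Eb(M_n)_{22}^{-2}$ decays exponentially, and $\Eb\ka'\le\Theta:=\sum_{n\ge0}\tau_n$. If $\lm_*=0$, then
\begin{equation}\label{e:Theta}
\Theta\le\frac2{\eps_*}\Big(1+\frac{2(c-f'(q))\,\Eb_*\ka}{a^2}\Big),\qquad a:=\frac{b_-\eps_*^2}{4(c-f'(q))}.
\end{equation}
\end{lemma}
\begin{proof}
Since $u(x)\le\psi_x\le1/(M_x)_{22}$, \eqref{e:u} gives $\Eb\ka'\le\Theta$. Non-negativity of the entries gives $\tau_{n+m}\le\tau_n\tau_m$. So it suffices to bound $\Theta$.

Let $\lm_*>0$. By Fatou's lemma, \eqref{e:hardy} applied to the minimizers $u$ gives $1\ge\ka\ge\sum_x\psi_x^2\,h(\Tr_x)$, where
\[
h:=(b_o-b_-)\ka^2/b_o^2+\beta(N_o-k)e^{-2F}
\]
has positive mean. By \eqref{e:psi}, \eqref{e:back} and $S\ge\lm_*/\sqrt k$, the product $\psi_x(M_x)_{22}$ is bounded below. Hence $\Theta<\infty$ by \eqref{e:many}.

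Let $\lm_*=0$. By \eqref{e:thomson} we have $\Pb_*(\ka\le a)\le\eps_*/(2(c-f'(q)))\le1/2$. Since $c\,\Pb(S=0)=f'(q)$, it follows that
\[
c\,\Pb(S\le a)\le1-\eps_*/2,\qquad c\,\Pb(S>a)\le c-f'(q).
\]
The energy bound $\ka\ge\sum_x\theta_x^2$ and \eqref{e:sandwich} give $\sum_jc^j\Eb V_a(M_j)^{-2}\le2\Eb_*\ka/a^2$. If $S_j>a$ for some $j<n$, then $(M_n)_{22}\ge(M_{j+1})_{22}\ge V_a(M_j)$. Decomposing according to the last such $j$, we get
\[
\tau_n\le(1-\eps_*/2)^n+(c-f'(q))\sum_{j<n}c^j\,\Eb V_a(M_j)^{-2}\,(1-\eps_*/2)^{n-1-j}.
\]
Summation over $n$ gives \eqref{e:Theta}.
\end{proof}

For $\lm_*=0$ we choose a vertex according to the current, that is, according to harmonic measure as in \cite{LPP}. By \eqref{e:kirchhoff},
\[
\Qb_n[\Phi]:=\frac1{\Eb\ka}\,\Eb\sum_{|x|=n}\theta_x\,\Phi(\Tr,x)
\]
defines a probability measure on pairs $(\Tr,x)$. By \eqref{e:many}, for every norm,
\begin{equation}\label{e:tilt}
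c^n\,\Eb\|M_n(-E)\|^{-1}=\Eb_*[\ka]\ \Qb_n\Big[\frac1{\ka_x}\cdot\frac{|\psi_x(-E)|}{\psi_x}\cdot\frac1{\|\psi_x(-E)M_x(-E)\|}\Big].
\end{equation}

\begin{lemma}\label{l:harmonic}
Let $\lm_*=0$, and suppose $\Eb_*[\ka/a+a/\ka]\le C_0$ for some $a>0$.
\begin{itemize}
\item[(a)] For $h\ge0$ and $j\le n$ we have $\Qb_n[h(\Tr_{x_j})]\le(1+C_0)\Eb_*[(1+\ka/a)h]$.
\item[(b)] If $\Pb_*(\Ac)\ge1/C_0$, then with $\Qb_n$-probability at least $\delta$ at least $\delta n$ of the trees $\Tr_{x_0},\dots,\Tr_{x_{n-1}}$ lie in $\Ac$, where $\delta=\delta(C_0)>0$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $v:=\min(\ka/a,1)$ and $w:=\max(\ka/a,1)$. Both $\Eb_*w$ and $\Eb_*[1/v]$ are at most $1+C_0$. By \eqref{e:kirchhoff}, $\Qb_n[h(\Tr_{x_j})]=\Qb_j[h(\Tr_{x})]$. By \eqref{e:sandwich} and \eqref{e:many}, this lies between $Z\Eb_*[vh]$ and $Z\Eb_*[wh]$ for a number $Z$ independent of $h$. Taking $h=1$ shows $1/\Eb_*w\le Z\le1/\Eb_*v$, and (a) follows. Since $\Pb_*(\Ac)^2\le\Eb_*[v\mathbf 1_\Ac]\,\Eb_*[1/v]$, the expected proportion of $j$ with $\Tr_{x_j}\in\Ac$ is at least some $2\delta(C_0)>0$. This gives (b).
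\end{proof}

\subsection{Stability under resonances}
Above $\lm_*$, rare resonances change some admittances by large amounts. The next lemma shows that such changes fade on their way to the root.

\begin{lemma}\label{l:contract}
If the model is not deterministic, then for all large $n$
\[
c^n\,\Eb\,|M_nw-M_nX|_1\le\tfrac14|w-X|_1,\qquad w\in\C,\ X\in[0,1].
\]
\end{lemma}
\begin{proof}
The variable $S$ is not constant, since otherwise $\ka$, and then $N_o$ and $b_o$, would be. By Lemma~\ref{l:smooth}, the singular part of the law of $\ka$ has mass $m<1$. A convolution is absolutely continuous as soon as one factor is. So $m\le f(m)$, which forces $m\le q$. The singular part of the law of $S$ therefore has mass at most $f'(q)/c$. We can thus write this law as $\sigma_1+\sigma_2$, where $\sigma_1$ has a bounded density and $\vartheta:=c\,\sigma_2(\R)<1$.

Let $j$ be the last index for which $S_j$ is drawn from $\sigma_1$, and condition on all variables other than $S_j$. Then $M_nw=g(S_j+w')$, where $g:=M_jA(b_j,0)$ and $w'\in\C\cup\{\infty\}$ are fixed. With $t:=(M_j)_{22}^{-2}\ge g_{21}^{-2}$ we have
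\[
|g(S_j+w')-g(\infty)|\le\frac{t}{|S_j+w'+g_{22}/g_{21}|}.
\]
Truncated at $1$, this has $\sigma_1$-integral at most $Ct\log(e/t)$. The same holds for $X$ in place of $w$. By Jensen's inequality and Lemma~\ref{l:decay}, $c^j\Eb[t\log(e/t)]\le Ce^{-\gamma j}$ for some $\gamma>0$. Hence, uniformly in $w$ and $X$,
\[
c^n\,\Eb|M_nw-M_nX|_1\le\vartheta^n+C\sum_{j<n}e^{-\gamma j}\vartheta^{n-1-j}=o(1/n).
\]
This proves the claim if $|w-X|>b_-/(2n)$. Otherwise $|(M_n)_{21}w+(M_n)_{22}|\ge(M_n)_{22}/2$, so that the left hand side is at most $2\tau_n|w-X|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:expansion}]
Fix $n$ as in Lemma~\ref{l:contract} with $\tau_n\le1/4$. Put $s=-\lm_*+z$ and
\[
D_x:=\ka_x(s)-\ka_x,\qquad R_x:=D_x-z\ka_x',\qquad r(z):=\Eb|R_o|_1,\qquad \zeta:=r(z)+|z|.
\]
We first show that $r=o(|z|)$ along every sequence on which $\zeta\to0$. Note that $\Eb|D_o|_1\le C\zeta$. Below, $x$ runs over generation $n$, and $Z$ is the number of vertices in earlier generations. The variable $\Pi:=Z|z|+\sum_x|D_x|$ tends to zero in probability. We fix a small $\delta>0$ and split the expectation $r$ over three events.

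\emph{Some $|D_x|$ exceeds $\delta/2$.} This event has probability $O(\zeta)$, so $z\ka_o'$ contributes $o(\zeta)$. By \eqref{e:psi},
\[
|D_o|_1\le|M_x\ka_x(s)-M_x\ka_x|_1+\omega_x,\qquad
\omega_x:=\sup_{w,X}\big|\,|M_x(s)w-X|_1-|M_xw-X|_1\big|,
\]
where $w$ runs over the Riemann sphere and $X$ over $[0,1]$. The variable $\omega_x$ does not involve $\Tr_x$, and $\Eb\sum_x\omega_x\to0$ by uniform continuity and dominated convergence. We sum over the $x$ with $|D_x|>\delta/2$. By Lemma~\ref{l:contract} the contribution of this event is at most
\[
\tfrac14\Eb\big[|D_o|_1;\,|D_o|>\delta/2\big]+o(\zeta)\le\tfrac14r+o(\zeta).
\]

\emph{All $|D_x|\le\delta/2$, and $\Pi\le\delta$.} The first two derivatives of $K\mapsto bK/(b+K)$ are uniformly bounded within distance $b_-/2$ of $[0,\infty)$. Applying Taylor's formula in $n$ successive generations, we get
\[
\Big|R_o-\sum_x\psi_x^2R_x\Big|\le C\Pi^2\le C\delta\Pi,
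\]
with $C$ depending only on $n$ and $b_-$. As $\ka'$ is integrable, $\Eb[|R_o|;\,|D_o|\le\delta/2]\le r+o(\zeta)$. The contribution is therefore at most $\tau_nr+o(\zeta)+C\delta\zeta$.

\emph{All $|D_x|\le\delta/2$, and $\Pi>\delta$.} On this event
\[
\delta\le Z|z|\mathbf 1\{\Pi>\delta\}+\sum_x|D_x|_1\mathbf 1\{\Pi-|D_x|>\delta/2\}.
\]
Since $\Pi-|D_x|$ does not involve $\Tr_x$, the right hand side has mean $o(\zeta)$. So the event has probability $o(\zeta)$.

Altogether $r\le r/2+(C\delta+o(1))\zeta$, with $C$ independent of $\delta$. Thus $r=o(|z|)$ along the sequence.

Consequently there is $r_0>0$ such that $|z|\le r_0$ and $r(z)\le2r_0$ imply $r(z)\le|z|$. The function $r$ is continuous on the connected set $\{z\in\Hb\mid|z|\le r_0\}$, and $r(\rmi\eta)\to0$ as $\eta\to0$. Hence $r(z)\le|z|$ on all of this set, and the first part applies to every sequence $z\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
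We know $\Delta\ge\lm_*$. By Lemma~\ref{l:Sigma} it remains to show that $(\lm_*,\lm_1)\setminus\Sigma$ is null for some $\lm_1>\lm_*$. For a deterministic model this follows from Lemma~\ref{l:window}~(b). Otherwise, suppose it is false. Then \eqref{e:criterion} holds along a sequence of regular energies $E\downarrow\lm_*$. By bounded convergence, Theorem~\ref{t:expansion} holds for the boundary values at these energies.

\emph{The case $\lm_*>0$.} Let $I_n:=\Eb\sum_{|x|=n}\theta_x$. We have $\theta_x\le1/V_1(M_x)$ and $u(x)\ge e^{-F_x}/V_1(M_x)$. By \eqref{e:kirchhoff},
\[
I_n\le c^n\,\Eb V_1(M_n)^{-1},\qquad I_{n+1}\ge(1+\lm_*\Eb e^{-F})I_n .
\]
For $n\ge1$ the first row of $M_n$ is entrywise at most the second, so $\|M_n\|\le2V_1(M_n)$. Hence $c^n\Eb\|M_n\|^{-1}>1$ for some $n$. By Theorem~\ref{t:expansion}, $M_n(-E)\to M_n$ in probability. This contradicts \eqref{e:criterion}.

\emph{The case $\lm_*=0$.} The derivative $F'=K'/(b+K)$ is positive and integrable. By Theorem~\ref{t:expansion} and \eqref{e:rec}, $e^{F(-E)-F}=1-EF'+\rho$ with $\Eb|\rho|_1=o(E)$. Also $\Eb|EF'|_1^2=o(E)$. Hence
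\[
\Re F(-E)=F-EF'+\xi\qquad\text{with}\qquad\Eb|\xi|_1=o(E).
\]
Choose $n=n(E)\le E^{-3/2}$ with $nE\to\infty$ and $n\,\Eb|\xi|_1\to0$. We work under $\Qb_n$ and use Lemma~\ref{l:harmonic} with $a=1$, which \eqref{e:thomson} permits. With $g_j:=E\sum_{i<j}F'_{x_i}$ we obtain
\begin{equation}\label{e:gain}
|\psi_{x_j}(-E)|=\psi_{x_j}e^{g_j+o(1)}\qquad\text{in probability, uniformly in }j\le n.
\end{equation}
Moreover $\Qb_n[g_n-g_j]\le CE(n-j)$, and $\Qb_n(g_n\ge\delta nE)\ge\delta$ for a fixed $\delta>0$. So the middle factor in \eqref{e:tilt} tends to infinity with probability bounded below. The first factor is at least $1$. It remains to show that $\|\psi_x(-E)M_x(-E)\|$ is tight, for then \eqref{e:tilt} tends to infinity, contrary to \eqref{e:criterion}.

The values $\ka_o(-E)$ and $\ka_x(-E)$ are tight by Theorem~\ref{t:expansion}. In view of \eqref{e:triang}, we need only bound $\psi_x$ and
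\[
\psi_x(M_x)_{21}=\sum_{j<n}\frac{\psi_x^2}{b_{x_j}\psi_{x_j}\psi_{x_{j+1}}}
\]
at $s=-E$. At $s=0$ the terms are positive, and by \eqref{e:psi} their sum is at most $1/\ka_x$, which is tight. Let $m:=\lfloor1/E\rfloor$. By \eqref{e:gain}, passing to $s=-E$ multiplies the terms with $j\ge n-m$ by at most $e^{2(g_n-g_{n-m})+o(1)}$, which is tight as well.

The sum of the remaining terms, and also $|\psi_x(-E)|^2$, is at most
\begin{equation}\label{e:far}
b_-^{-1}n\,e^{2g_n+o(1)}(\psi_x/\psi_{x_{n-m}})^2 .
\end{equation}
We have $\Qb_n[\psi_x/\psi_{x_{n-m}}]=\Qb_n[h(\Tr_{x_{n-m}})]$ for $h:=\ka^{-1}\sum_{|y|=m}\theta_y\psi_y\le1$, and
\[
(\Eb_*h)^2\le\Eb_*[\ka h]\,\Eb_*[1/\ka]\le C\tau_m .
\]
This is exponentially small in $1/E$, whereas $\Qb_n[g_n]\le CE^{-1/2}$. So \eqref{e:far} tends to zero in probability.
\end{proof}

\section{Nearly critical trees}\label{s:critical}

This section proves Theorem~\ref{t:critical}, whose assumptions are in force. Constants depend only on $B$, and $\eps$ is small. We have $\lm_*=0$, $\lm^*=4$ and $p_0\ge p_2-\eps$. Since $2/B\le f''\le B$ on $[0,1]$, Taylor expansion of $f$ at $1$ and at $q$ shows that $1-q$ and $\eps_*$ are both comparable to $\eps$.

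\subsection{Extended states below the crossover}
We first record how the admittance scales.

\begin{lemma}\label{l:moments}
We have $\Pb_*(\eps^2F'\ge1/C)\ge1/C$ and
\[
\Eb_*\big[(\ka/\eps)^3+\eps/\ka+(\eps^2K')^2+(1+\ka/\eps)\,\eps^5|F''|\big]\le C .
\]
\end{lemma}
\begin{proof}
The bound on $\eps/\ka$ is \eqref{e:thomson}. From $K-\ka=K\ka$ and $\Eb K=c\,\Eb\ka$ we get $\Eb\ka^2\le\eps\Eb\ka$. Hence $\Eb_*\ka\le\eps$ and $\Eb_*\ka^2\le\eps^2$. Likewise
\[
2\Eb\ka^3\le\Eb[K^2-\ka^2]=\eps\Eb\ka^2+f''(1)(\Eb\ka)^2\le C\eps^4 .
\]
Now \eqref{e:Theta} gives $\Theta\le C/\eps$. Square the sum in \eqref{e:u} and group pairs of vertices by their last common ancestor $y$. As $u(y)^4\le(M_y)_{22}^{-2}$, this yields $\Eb(\ka')^2\le\Theta(1+2c\Theta+B\Theta^2)$. Therefore $\Eb(K')^2\le C\eps^{-3}$.

Differentiating \eqref{e:u} gives $|\ka''|=2\sum_y\psi_y^2F_y'\ka_y'$. So $\Eb|\ka''|\le2\Theta\,\Eb(K')^2\le C\eps^{-4}$. Further, $\Eb|K''|=c\,\Eb|\ka''|$ and $|\ka''|\le(1-\ka)|K''|+2(K')^2$. Hence
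\[
\Eb[\ka|K''|]\le\eps\Eb|\ka''|+2\Eb(K')^2\le C\eps^{-3}.
\]
Since $|F''|\le|K''|+(K')^2$, the upper bounds follow on dividing by $1-q$.

Finally, $\Eb K'=1+c\,\Eb\ka'$ and $K'-\ka'\le2\ka K'$ give $\Eb[\ka K']\ge1/2$. By H\"older's inequality, the $L^{3/2}(\Pb_*)$-norm of $\eps^2K'$ is bounded below, while its $L^2(\Pb_*)$-norm is bounded above. So $\Pb_*(\eps^2K'\ge1/C)\ge1/C$. It remains to note that $F'=(1-\ka)K'$ and $\Pb_*(\ka>1/2)\le2\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:critical}~(b)]
Consider any sequence of admissible offspring distributions and numbers $t>0$ with $t/\eps^3\to0$. We must show that $(0,t)\setminus\Sigma$ has measure $o(t)$. Choose $n$ with $nt/\eps^2\to\infty$ and $nt^2/\eps^5\to0$. Then also $n\eps\to\infty$. We work under $\Qb_n$, with $E$ independent and uniform in $(0,t)$. Let $\|M\|_\eps$ be the Euclidean norm of ${\rm diag}(1/\eps,1)\,M\,{\rm diag}(\eps,1)$. We use Lemma~\ref{l:harmonic} with $a=\eps$.

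By Lemma~\ref{l:moments} and $\ka(t)\le\ka+tK'$, the variables $\ka_o(t)/\eps$, $\ka_x(t)/\eps$ and $\eps/\ka_x$ are tight. Write $M=M_x(s)$. The functions
\[
h_1:=M_{11}/M_{21},\qquad h_2:=M_{12}/M_{22},\qquad h_3:=\ka_x+M_{22}/M_{21}
\]
of $s$ lie in $\Bc$. Indeed, $h_1$ and $h_2$ are the images of $\infty$ and $0$ under $M$, and for $h_3$ we use \eqref{e:back}. At $s=t$ we have $M_{21}\ge n$, and hence
\[
h_2(t)\le h_1(t)=\ka_o(t)+\psi_x(t)/M_{21}\le\ka_o(t)+1/n,\qquad h_3(t)\ge\ka_x(0).
\]
By Lemma~\ref{l:boole}, the values of $h_1/\eps$, $h_2/\eps$, $\ka_x/\eps$ and $\eps/h_3$ at $s=-E$ are tight. For all $s$,
\[
\psi_xM_{21}=1/h_3,\quad\psi_xM_{22}=1-\ka_x/h_3,\quad M_{11}=h_1M_{21},\quad M_{12}=h_2M_{22}.
\]
So $\|\psi_x(-E)M_x(-E)\|_\eps$ is tight.

The function $H:=\sum_{j<n}F_{x_j}$ lies in $\Bc$, and $\Qb_n[t^2|H''|]\le Cnt^2/\eps^5\to0$. By Lemma~\ref{l:boole}, $|\psi_x(-E)|/\psi_x=e^{EH'+o(1)}$ in probability. By Lemma~\ref{l:harmonic}~(b), we have $H'\ge\delta n/\eps^2$ on an event of probability at least $\delta$ which does not involve $E$.

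As $\Eb_*\ka\ge\eps/C$, the integrand in \eqref{e:tilt}, multiplied by $\Eb_*\ka$, tends to infinity in probability on this event. By Fubini's theorem, $c^n\Eb\|M_n(-E)\|_\eps^{-1}>1$ for all $E\in(0,t)$ outside a set of measure $o(t)$. Theorem~\ref{t:criterion} completes the proof.
\end{proof}

\subsection{No extended states above the crossover}
As in \cite{BO}, we smooth the law of the admittance on the hyperbolic plane. The point is to find the size of the resulting spectral gap, which is $E^{1/3}$.

Fix a regular $E$. Let $\widetilde S$ be $S(-E)$ conditioned on all $\widehat N$ trees being finite. It is real. Let $\widetilde M_n$ be a product of $n$ independent copies of $A(1,\widetilde S)$. On $L^2(\Hb)$, with hyperbolic area, define the contraction $T\ph:=\Eb[\ph\circ\widetilde M_1^{-1}]$.

\begin{lemma}\label{l:gap}
If $E\ge\eps^3$, then $\sum_{n\ge0}\|T^n\|\le C\max(1,E^{-1/3})$.
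\end{lemma}
\begin{proof}
We first find a constant $\gamma>0$ and an integer $1\le\ell\le\max(1,E^{-1/3})$ such that, for an independent copy $\widetilde S'$,
\begin{equation}\label{e:two}
\Pb\big(|\widetilde S-\widetilde S'|\ge\gamma/\ell\big)\ge\gamma/\ell,\qquad
\Pb\big(|(\widetilde M_\ell)_{21}|\ge\ell/2\big)\ge1/2 .
\end{equation}
The number of trees in $\widetilde S$ has bounded mean, and takes each of the values $0$ and $1$ with probability at least $1/C$. Each of them is a Galton--Watson tree $\Fr$ with offspring distribution $(p_jq^{j-1})$, of mean $1-\eps_*$. Let $Z_i$ be its generation sizes and ${\rm ht}(\Fr)$ its number of generations.

The numbers $v_i:=\Pb(Z_i>0)$ satisfy $v_{i+1}\le v_i-p_2qv_i^2$, so $v_i\le C/i$. Since $\Eb Z_i\le1$, it follows that
\[
\Pb\big({\rm ht}(\Fr)>h\text{ or }|\Fr|>h^2\big)\le C/h .
\]
For $h\le1/\eps$, the sum $Y:=\sum_{h\le i<2h}Z_i$ satisfies $\Eb Y\ge h/C$, $\Eb Y^2\le Ch^3$ and $\Pb(Y>0)\le C/h$. The Paley--Zygmund inequality, given $Y>0$, yields $\Pb(|\Fr|\ge h^2/C)\ge1/(Ch)$. Hence there is a constant $R\ge1$ such that for $1\le\ell\le1/\eps$:
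\begin{itemize}
\item With probability at least $1/(C\ell)$, ${\rm ht}(\Fr)\le R\ell$ and $\ell^2/C\le|\Fr|\le R^2\ell^2$.
\item With probability at least $1/2$, the trees occurring in $\widetilde M_\ell$ all have height at most $R\ell$, and their total size is at most $R^2\ell^2$.
\end{itemize}

On $\Fr$, the inverse $G$ of $\Delta+\mathbf 1_{\{o\}}$ has entries in $[1,{\rm ht}(\Fr)]$. At $s=-E$ we have $u=1+EGu$ and $\ka(-E)=-E\sum_xu(x)$. So, if $E|\Fr|\,{\rm ht}(\Fr)\le1/2$, then $1\le u\le2$ and
\[
E|\Fr|\le-\ka(-E)\le2E|\Fr| .
\]
Put $\zeta:=1/(12R^3)$. For $E\le\zeta$ take $\ell:=\lfloor(\zeta/E)^{1/3}\rfloor$. The first item then gives the first half of \eqref{e:two}. On the event in the second item, $\sum_{j<\ell}|\widetilde S_j|\le1/(4\ell)$. The numbers $y_j:=(\widetilde M_j)_{21}$ satisfy $y_0=0$, $y_1=1$ and $y_{j+2}-2y_{j+1}+y_j=\widetilde S_jy_{j+1}$. Hence $|y_j-j|\le\frac14\max_{i\le\ell}|y_i|$ for $j\le\ell$, and so $y_\ell\ge2\ell/3$. For $E>\zeta$ take $\ell=1$. Then $(\widetilde M_1)_{21}=1$, and a single leaf has $|\ka(-E)|=E/|E-1|\ge\zeta$. This proves \eqref{e:two}.

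It now suffices to show $\|T^{2\ell}\|^2\le1-\tau$ for some $\tau=\tau(\gamma)>0$. Suppose $\|\ph_0\|=1$, $\ph_j:=T^j\ph_0$ and $\|\ph_{2\ell}\|^2>1-\tau$. We have
\[
\|\ph_j\|^2-\|\ph_{j+1}\|^2=\tfrac12\Eb\|\ph_j(\cdot+\widetilde S-\widetilde S')-\ph_j\|^2 .
\]
For some $j<\ell$, this is at most $\tau/\ell$ both at $j$ and at $j+\ell$. By \eqref{e:two}, each of $\ph_j$ and $\ph_{j+\ell}$ is moved by at most $\sqrt{2\tau/\gamma}$ in norm by some translation of length at least $\gamma/\ell$. Comparing $m$ disjoint translates, we see that their norms on any vertical strip of width $\gamma/\ell$ are at most $m^{-1/2}+m\sqrt{2\tau/\gamma}$ for every $m\ge1$. So their norms on strips of width $4/\ell$ are $o(1)$ as $\tau\to0$, uniformly in $\ell$.

Also $\Eb\|\ph_j\circ\widetilde M_\ell^{-1}-\ph_{j+\ell}\|^2\le\tau$. Hence there is $g\in\SL$ with $|g_{21}|\ge\ell/2$ and $\|\ph_j\circ g^{-1}-\ph_{j+\ell}\|^2\le2\tau$. Since $(gw-g\infty)(w-g^{-1}\infty)=-g_{21}^{-2}$, every $w\in\Hb$ satisfies
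\[
|\Re w-g^{-1}\infty|\le2/\ell\qquad\text{or}\qquad|\Re gw-g\infty|\le2/\ell .
\]
Thus $\|\ph_j\|=o(1)$, which contradicts $\|\ph_j\|^2>1-\tau$ for small $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:critical}~(a)]
Let $E\in\Sigma$ with $E\ge\eps^3$. Under $\Pb_*$, the law $\Lambda$ of $\ka(-E)$ is carried by $\Hb$. Let $J$ be the number of children of the root with infinite subtrees. Then $\Pb_*(J\ge2)=\eps_*$. From $\Eb J(J-1)=f''(1)(1-q)^2$ we get $\Eb[J^2\mid J\ge2]\le C$.

Let $\Lambda_2$ be the law of $\ka(-E)$ given $J\ge2$. With $W(w,r)$ the hyperbolic ball, put $\ph(w):=\Lambda(W(w,1))$ and $\ph_2(w):=\Lambda_2(W(w,1))$. These are non-zero elements of $L^2(\Hb)$. By \eqref{e:rec}, $\ph=(1-\eps_*)T\ph+\eps_*\ph_2$. Hence
\[
\|\ph\|\le\eps_*\sum_{n\ge0}\|T^n\|\,\|\ph_2\|.
\]

We claim $\|\ph_2\|\le C\|\ph\|$. In this paragraph all admittances are taken at $-E$. Condition on $J$, and let $\ka_1,\dots,\ka_J$ belong to the infinite subtrees. If $\Im\ka_1$ is the largest of their imaginary parts, then $\ka_o$ is within hyperbolic distance $\log J$ of $g\ka_1$. Here $g:=A(1,\Re(K_o-\ka_1))$ is an isometry independent of $\ka_1$. By symmetry and Minkowski's inequality,
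\[
\|\ph_2\|\le\Eb\big[J\,\|\Lambda(W(\cdot,1+\log J))\|\ \big|\ J\ge2\big].
\]
Since $\Lambda(W(w,r))\le C\int_{W(w,r+1)}\ph$, we have $\|\Lambda(W(\cdot,r))\|\le Ce^r\|\ph\|$. The claim follows.

Lemma~\ref{l:gap} now gives $1\le C\eps\max(1,E^{-1/3})$. For small $\eps$ this forces $E\le C\eps^3$, and we conclude by Lemma~\ref{l:Sigma}.
\end{proof}

\section{Examples}\label{s:examples}

By \eqref{e:rec}, Lemma~\ref{l:Sigma} remains true, with the same $\Sigma$, if only the offspring distribution of the root is changed.

\subsection{Percolation and sparse random graphs}
Away from its root, a percolation cluster of the $(d+1)$-regular tree has binomial offspring with parameters $d$ and $p$. For $p>1/d$ there is almost surely an infinite cluster, and Theorem~\ref{t:main} applies. For $p\le1/d$ all clusters are finite. This proves Corollary~\ref{c:perc}. By Theorem~\ref{t:critical}, for fixed $d$ the absolutely continuous spectrum ends at an energy of order $(p-1/d)^3$ as $p\downarrow1/d$.

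The local limit of the Erd\H{o}s--R\'enyi graph of mean degree $c$ has Poisson offspring. On survival, its Laplacian has absolutely continuous spectrum in an interval $[0,\lm_1]$ for every $c>1$, and $\sup\sac(\Delta)$ is of order $(c-1)^3$ as $c\downarrow1$.

\subsection{Random conductances}
On the $(k+1)$-regular tree, $k\ge2$, take independent weights with values $b_-$ and $1$. However small $b_-$ is, the spectrum begins at $b_-(\sqrt k-1)^2$ with an interval of absolutely continuous spectrum. So no strength of this kind of disorder produces complete localization.

\appendix
\section{Two tools from analysis}

We use the following special case of the Fourier decay theorem in \cite{Li}.

\begin{thm}[Li]\label{t:Li}
Let $\sigma$ be a compactly supported probability measure on $\SL$ whose support generates a Zariski dense semigroup. Let $\nu$ be the probability measure on $\R\cup\{\infty\}$ with $\sigma*\nu=\nu$. Then there is $\gamma>0$ such that, for every $\chi\in C_c^\infty(\R)$,
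\[
\int e^{\rmi\xi y}\chi(y)\,d\nu(y)=O(|\xi|^{-\gamma}),\qquad|\xi|\to\infty .
\]
\end{thm}

The members of $\Bc$ are the complete Bernstein functions of \cite{SSV}. Their values on the positive axis control most of their boundary values.

\begin{lemma}\label{l:boole}
For every $\delta>0$ there is $L$ with the following property. If $0\neq h\in\Bc$ and $t>0$, then for all $E\in(0,t)$ outside a set of measure at most $\delta t$
\[
h(t)/L\le|h(-E)|\le Lh(t),
\]
and, provided $h''(0)$ is finite,
\[
|h(-E)-h(0)+Eh'(0)|\le Lt^2|h''(0)|.
\]
\end{lemma}
\begin{proof}
Consider a Stieltjes function $g(s)=a+\int_{[0,\infty)}(\lm+s)^{-1}d\mu(\lm)$ with $a\ge0$ and $\mu\ge0$. For $E\in(0,t)$, the constant and the part $\lm>2t$ contribute at most $3g(t)$ to $|g(-E)|$. The rest is the Cauchy transform of a measure of mass at most $3tg(t)$. By the weak $L^1$ inequality for Cauchy transforms, $|g(-E)|\le Lg(t)$ outside a set of measure $\delta t/3$, with $L=L(\delta)\ge1$.

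By \cite[Theorems~6.2 and~7.3]{SSV}, $1/h$ and $g(s):=(h(s)-h(0))/s$ are Stieltjes functions. This gives the first claim. If $h''(0)$ is finite, then $(g(0)-g(s))/s$ is a Stieltjes function too, and it is bounded by $|h''(0)|/2$ on $(0,\infty)$. This gives the second.
\end{proof}

\end{document}
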